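# On the Approximability of Partial Scheduling: Beating 1 − 1/e for Interval Selection and Unrelated Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** In partial scheduling only some of the given jobs have to be processed. Nederlof and Swennenhuis determined for which variants $k$ jobs can be scheduled in $f(k)n^{\mathcal O(1)}$ time. We ask how many jobs can be scheduled in polynomial time. For their most general variant without precedence constraints (unrelated machines, release dates and deadlines), and for the Job Interval Selection Problem, the best known guarantee has been a fraction $1-1/e-\varepsilon$ of the optimum since 2001.

We make two contributions. First, we give a deterministic polynomial time algorithm with guarantee $2/3-\varepsilon$ for both problems. Second, on $m$ identical machines we achieve $1-\mathcal O(\log m/m)$, where the best earlier bound was $1-\mathcal O(\sqrt{\log m/m})$. For Job Interval Selection this is optimal up to the logarithmic factor, and such a factor cannot be avoided entirely: achieving $1-\delta\log\log m/m$ is NP-hard for some constant $\delta>0$.

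## 1 Introduction

A scheduler with more jobs than capacity has to decide both which jobs to process and when to process them. Nederlof and Swennenhuis [21] call this *partial scheduling*, and they classified its variants by their complexity in the number $k$ of processed jobs. Without precedence constraints, all their variants can be solved in $2^{\mathcal O(k)}n^{\mathcal O(1)}$ time. This takes care of $k=\mathcal O(\log n)$. For larger $k$, the natural question is how close to the largest feasible $k$ a polynomial time algorithm can get.

**Partial Scheduling and Interval Selection.** In this form the problem is known as *throughput maximization*. Its classical abstraction is the *Job Interval Selection Problem* (JISP). Every job comes with a list of time intervals, and one seeks as many disjoint intervals as possible, at most one per job. Unrelated machines fit this model, because their time axes can be laid out one after another.

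A greedy algorithm schedules half of the optimum [25]. In 2001, Chuzhoy, Ostrovsky and Rabani [10] improved this to $1-1/e-\varepsilon\approx0.632$ by rounding a configuration LP. That bound has since been beaten when the machines are identical and each job has a single time window [2, 8, 17, 27]. These algorithms use that a job can slide within its window. To the best of our knowledge, $1-1/e-\varepsilon$ is still the best known guarantee for JISP and for unrelated machines with release dates and deadlines.

### 1.1 Our Results

We use the three-field notation (see Section 2), extended as follows.

**Definition 1.1.** The objective $\max k$ asks, for a given bound $C_{\max}$ on the makespan, for a feasible schedule with as many jobs as possible. An algorithm has *guarantee* $\rho$ if it always schedules at least $\rho\cdot\mathrm{OPT}$ jobs, where $\mathrm{OPT}$ is this maximum.

Table 1 lists our results, grouped into result types **[A]**–**[C]** by method.

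| | Problem | Earlier guarantee | This paper | Result Type |
|---|---|---|---|---|
| 1 | JISP | $1-1/e-\varepsilon$ [10] | $2/3-\varepsilon$ | **[A]** |
| 2 | $R\mid r_j,d_j\mid\max k$ | $1-1/e-\varepsilon$ [10] | $2/3-\varepsilon$ | **[A]** |
| 3 | $P\mid r_j,d_j\mid\max k$, large $m$ | $1-\mathcal O(\sqrt{\log m/m})-\varepsilon$ [17] | $1-\mathcal O(\log m/m)$ | **[B]** |
| 4 | JISP on $m$ identical machines | | $1-\mathcal O(\log m/m)$ | **[B]** |
| 5 | JISP on $m$ identical machines | | $1-\delta\log\log m/m$ is NP-hard | **[C]** |

*Table 1: Approximability of partial scheduling without precedence constraints. The earlier bound in row 2 is stated for explicitly listed intervals. Our algorithms are deterministic and allow time data in binary.*

### 1.2 Our new Methods

**One Machine and Unrelated Machines.** Our main result is of type **[A]**.

**Theorem 1.2.** *For every $\varepsilon>0$, JISP and $R\mid r_j,d_j\mid\max k$ admit a deterministic polynomial time algorithm with guarantee $2/3-\varepsilon$.*

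The algorithm uses no linear program. It is a local search that exchanges $\mathcal O(\log n)$ jobs at a time and finds the exchanges by color coding. We take this framework from the work on set packing, in particular from Cygan [11].

The analyses for set packing need each member of the current solution to conflict with very few members of the optimum. For intervals this fails, since one long interval can block many short ones. Our key observation is that a bound on the *total* number of conflicts is enough. Two schedules $A$ and $O$ have at most $|O|+2|A|$ conflicting pairs. On the other hand, after a cleaning step, a local optimum $A$ has roughly $3|O|-|A|$ conflicts or more with $O$. Together these give $2|O|\lesssim3|A|$. To find the exchanges in polynomial time, we first cut the time axis into blocks.

**Many Identical Machines.** Result type **[B]** improves the loss of Im, Li and Moseley [17] almost quadratically.

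**Theorem 1.3.** *On $m\ge2$ identical machines, JISP and $P\mid r_j,d_j\mid\max k$ admit a deterministic algorithm with guarantee $1-(10\lceil\log_2m\rceil+6)/m$. Its run time is polynomial also when $m$ is part of the input.*

Independent rounding of a fractional schedule changes the load by about $\sqrt m$. We round in stages instead, each of which halves the fractional part and costs only ten extra machines. Halving schemes of this kind go back to Karmarkar and Karp [19], and Bansal and Kulkarni [4] used one for flow time.

One might hope for a loss of $\mathcal O(1/m)$. Result type **[C]** rules this out.

**Theorem 1.4.** *There is a $\delta>0$ such that, for every sufficiently large fixed $m$, it is NP-hard to distinguish JISP instances on $m$ identical machines in which all jobs can be scheduled from those in which at most a fraction $1-\delta\log\log m/m$ can be scheduled.*

The reduction nests layers of Label Cover instances inside each other. Chuzhoy and Naor [9] used this idea for machine minimization.

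### 1.3 Related Work

Spieksma [25] proved that JISP is APX-hard and that its natural LP has integrality gap 2. Bar-Noy et al. [5] gave constant guarantees for identical and unrelated machines. Van Bevern et al. [7] showed that JISP is fixed-parameter tractable in $k$.

For one window per job on identical machines, Im et al. [17] obtained $0.644$ and Armbruster et al. [2] obtained $3/4-\varepsilon$. After further work by Tong and Xu [27], Cherniavskii et al. [8] reached $11/12-\varepsilon$. In that special case Theorem 1.2 is weaker than these results, while Theorem 1.3 is stronger for large $m$.

Local search for set packing was analysed by Hurkens and Schrijver [16]. Exchanges of logarithmic size appear in [6, 12], and [11, 14, 26] find them in polynomial time. Our peeling argument follows [11, 12], and Lemma 3.6 is a variant of a lemma of Cygan [11]. Block decompositions were introduced in [10] and refined in [2, 17]. We prove the versions that we need.

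The question in [21] about unit jobs with precedence constraints on three machines has been answered by a subexponential algorithm [22] and then by a polynomial one [23]; see also [18].

### 1.4 Organization of this paper

Section 2 sets up a common model for all rows of Table 1. Sections 3, 4 and 5 prove Theorems 1.2, 1.3 and 1.4, and Section 6 lists open questions. Lemmas marked with † are proved in Appendix A.

## 2 Preliminaries: Windows, Placements and Schedules

In the notation $\alpha\mid\beta\mid\gamma$ of Graham et al. [15], $P$ stands for identical machines and $R$ for unrelated machines. On unrelated machines, job $j$ takes time $p_{ij}$ on machine $i$. Release dates $r_j$, deadlines $d_j$ and processing times are integers, and jobs are not preempted.

We work in the following model. There are $n\ge2$ jobs, and each has a non-empty list of *windows* $(r,d,p)$ with $p\ge1$ and $r+p\le d$. A *placement* of a job consists of the job and an interval $[s,s+p)$, where $s$ is an integer with $r\le s\le d-p$ for one of its windows.

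The *load* of a set of placements at time $t$ is the number of its intervals that contain $t$. An *$m$-schedule* is a set of placements of distinct jobs with load at most $m$ everywhere. By greedy interval coloring, it can be distributed over $m$ machines. A *schedule* is a 1-schedule. Two placements *conflict* if their intervals intersect or they belong to the same job. In particular, a placement conflicts with itself.

JISP is the case in which $d=r+p$ for all windows. For the other problems, we cap all deadlines at $C_{\max}$ and discard the jobs that fit nowhere. Then $P\mid r_j,d_j\mid\max k$ is the case of one window per job. For $R\mid r_j,d_j\mid\max k$, give job $j$ the window $(r_j+iC_{\max},\,d_j+iC_{\max},\,p_{ij})$ for each machine $i$ on which it fits. This is an equivalent instance with one machine. It therefore suffices to prove Theorem 1.2 for schedules and Theorem 1.3 for $m$-schedules.

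We use *perfect hash families* [1, 20]. Given a set $U$ and an integer $h$, one can compute in $2^{\mathcal O(h)}|U|^{\mathcal O(1)}$ time a family of maps $U\to\{1,\dots,h\}$ such that every subset of size at most $h$ is mapped injectively by some member.

## 3 Result Type A: Interval Selection and Unrelated Machines

Fix an integer $q\ge3$ and put $K=2q^3$. In this section, a *constant* is a number that depends only on $q$. We first restrict the instance to polynomially many placements.

**Lemma 3.1 (†).** *In polynomial time one can compute a partition of the time axis into intervals, called blocks, and a set $\mathcal P$ of placements that each lie inside one block, with the following property. There is a schedule $O\subseteq\mathcal P$ with $|O|\ge(1-2/q)\mathrm{OPT}$ that has at most $K$ placements in every block.*

**Notation for Exchanges.** Let $A\subseteq\mathcal P$ be the current schedule. For $X\subseteq\mathcal P$, let $N(X)$ be the set of members of $A$ that conflict with some member of $X$. We call $X$ *improving* if it is a schedule and $|X|>|N(X)|$. In that case $(A\setminus N(X))\cup X$ is a schedule that is larger than $A$.

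**Definition 3.2.** The *footprint* of $x\in\mathcal P$ is
$$F(x)=\{\text{the job of }x,\ \text{the block of }x\}\cup N(x).$$
For a set $X$ we write $F(X)=\bigcup_{x\in X}F(x)$.

Two placements with disjoint footprints do not conflict, and they have no common neighbor in $A$.

**Definition 3.3.** A *chain* of width $w$ and length $L$ is a sequence of possibly empty sets $X_1,\dots,X_L\subseteq\mathcal P$ such that

- $X_1\cup\dots\cup X_L$ is a schedule,
- $|F(X_i)|\le w$ for all $i$, and
- $F(X_i)\cap F(X_{i'})=\emptyset$ whenever $|i-i'|\ge2$.

The chain is *improving* if its union is improving.

**The Algorithm.** Improving chains can be found by dynamic programming.

**Lemma 3.4.** *Let $w$ be a constant and $L=\mathcal O(\log n)$. There is a polynomial time algorithm that either returns an improving set or correctly reports that no improving chain of width $w$ and length $L$ exists.*

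*Proof.* Call a schedule $Z\subseteq\mathcal P$ with $|F(Z)|\le w$ a *piece*. A piece has at most $w$ members, so there are polynomially many pieces. Let $U$ consist of the jobs, the blocks and the members of $A$. We try every $\chi\colon U\to\{1,\dots,wL\}$ from a perfect hash family.

A *state* is a tuple $(i,Y,C,g)$, where $0\le i\le L$, $Y$ is a piece, $C$ is a set of colors and $g$ is an integer with $|g|\le wL$. For $i<L$ there is a transition
$$(i,Y,C,g)\ \longrightarrow\ \bigl(i+1,\ Z,\ C\cup\chi(F(Y)),\ g+|Z\setminus Y|-|N(Z)\setminus N(Y)|\bigr)$$
for every piece $Z$ such that $Y\cup Z$ is a schedule and $\chi(F(Z))\cap C=\emptyset$. We search for a path from $(0,\emptyset,\emptyset,0)$ to a state with $g>0$. Since $2^{wL}=n^{\mathcal O(1)}$, the numbers of states and of colorings are polynomial.

Consider any path from the initial state. Pieces at distance at least two along the path have disjoint footprints, and consecutive pieces together form a schedule. Hence the union $X$ of the pieces is a schedule. Each member of $X$ or of $N(X)$ arises from one piece or from two consecutive pieces, so the final value of $g$ equals $|X|-|N(X)|$. Thus $g>0$ implies that $X$ is improving.

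Conversely, the total footprint of an improving chain has size at most $wL$, so some $\chi$ is injective on it. For this $\chi$, the chain gives a path that ends with $g>0$. ∎

Define the constants
$$\lambda=(q+2)^q,\qquad\Gamma=\lambda(K+2)^q,$$
and let $\theta=\theta(q,\Gamma)\ge2$ be the constant from Lemma 3.6 below. We use $w=\theta\lambda$ and $L=\lceil\theta\log_2n\rceil$.

> **Algorithm 1.**
> 1. Compute the blocks and $\mathcal P$ with Lemma 3.1, and set $A=\emptyset$.
> 2. While Lemma 3.4 returns an improving set $X$, replace $A$ by $(A\setminus N(X))\cup X$.
> 3. Return $A$.

**Runtime.** Every iteration enlarges $A$, so there are at most $n+1$ calls to Lemma 3.4. The total time is polynomial.

**Correctness of algorithm.** We need two ingredients. The first says that conflicts are sparse on average.

**Lemma 3.5.** *For any schedules $O'$ and $A'$, at most $|O'|+2|A'|$ pairs in $O'\times A'$ conflict.*

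*Proof.* At most $|A'|$ pairs share a job. If two intervals intersect, then one of them contains the start of the other. The start of an interval of one schedule lies in at most one interval of the other schedule. Hence at most $|O'|+|A'|$ pairs intersect. ∎

The second ingredient finds a small, path-like dense subgraph in any graph that has noticeably more edges than vertices.

**Lemma 3.6 (†).** *For all positive integers $q,\Gamma$ there is an integer $\theta\ge2$ with the following property. Let $H$ be a loopless multigraph with $\nu$ vertices and more than $(1+1/q)\nu$ edges. Suppose that a symmetric relation, called interference, is given on its edges, and that each edge interferes with at most $\Gamma$ edges. Then there are edge sets $Y_1,\dots,Y_\ell$ with $\ell\le\theta\log_2\nu$ such that*

1. *$|Y_t|\le\theta$ for all $t$;*
2. *no edge of $Y_t$ interferes with an edge of $Y_{t'}$ if $|t-t'|\ge2$;*
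3. *$Y_1\cup\dots\cup Y_\ell$ has more edges than incident vertices.*

**Lemma 3.7.** *Let $A$ be the output of Algorithm 1, and let $O$ be as in Lemma 3.1. Then*
$$\Bigl(1-\frac1q\Bigr)|O|\le\Bigl(\frac32+\frac7{2q}\Bigr)|A|.$$

*Proof.* We know that there is no improving chain of width $w$ and length at most $L$. Consider the bipartite graph of conflicts between $O$ and $A$, where a common member appears on both sides.

Every $a\in A$ has at most $K+1$ neighbors in $O$: at most $K$ in its block and at most one with the same job. Let $O_0$ be the set of members of $O$ with at most $q$ neighbors. By Lemma 3.5,
$$|O|-|O_0|\le(|O|+2|A|)/q.\tag{1}$$

*Step 1: Peeling.* Put $A_0=A$, and for $i=0,\dots,q-1$ define
$$D_i=\{o\in O_i:|N(o)\cap A_i|\le1\},\qquad O_{i+1}=O_i\setminus D_i,\qquad A_{i+1}=A_i\setminus N(D_i).$$
We prove the following by induction on $i$.

$(\ast_i)$ Every $o\in D_i$ has exactly one neighbor $\pi(o)$ in $A_i$, and $\pi$ is injective on $D_i$.

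Assume $(\ast_l)$ for all $l<i$, and let $D=D_0\cup\dots\cup D_{i-1}$. Then $\pi$ is a bijection from $D$ to $A\setminus A_i$. Define a digraph on $O_0$ with an arc $x\to x'$ whenever $x'\in D\setminus\{x\}$ and $\pi(x')\in N(x)$. Its out-degrees are at most $q$ and its in-degrees are at most $K+1$.

If $x\in D_l$ with $l<i$, then all neighbors of $x$ other than $\pi(x)$ lie outside $A_l$. So the arcs leaving $x$ end in sets $D_{l'}$ with $l'<l$. Consequently every directed path has at most $i\le q-1$ arcs.

For $Y\subseteq O_i$, let $T(Y)$ be the set of vertices reachable from $Y$, including $Y$ itself. For a single $o\in O_i$ we have $|T(o)|\le(q+1)^{q-1}$. Each member of $O_0$ has a footprint of size at most $q+2$, so
$$|F(T(o))|\le\lambda.\tag{2}$$

Let $X=T(Y)$, so that $X\setminus Y\subseteq D$. Members of $D$ have no neighbors in $A_i$, so a neighbor of $X$ in $A_i$ is a neighbor of $Y$. A neighbor of $X$ outside $A_i$ equals $\pi(x')$ for some $x'\in D$, and this $x'$ lies in $X\setminus Y$ by the definition of the arcs. Therefore
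$$|T(Y)|-|N(T(Y))|\ \ge\ |Y|-|N(Y)\cap A_i|.\tag{3}$$

If $(\ast_i)$ fails, then some $Y\subseteq D_i$ with $|Y|\le2$ has $|N(Y)\cap A_i|<|Y|$. The set $T(Y)\subseteq O$ is a schedule. By (2) and (3) it is an improving chain of length one and width $2\lambda\le w$, a contradiction. This completes the induction.

The sets $\pi(D_0),\dots,\pi(D_{q-1})$ are disjoint subsets of $A$. So we can fix an index $i<q$ with
$$|D_i|\le|A|/q.\tag{4}$$
From now on $T$ refers to this index. Note also that
$$|O_0|-|O_i|=|A|-|A_i|.\tag{5}$$

*Step 2: Few placements have two neighbors.* Let $H$ be the multigraph on $A_i$ with one edge for each $o\in O_i$ that has exactly two neighbors in $A_i$. The edge joins these two neighbors. We claim that
$$|E(H)|\le(1+1/q)|A_i|.\tag{6}$$

Say that edges $o$ and $o'$ interfere if $F(T(o))\cap F(T(o'))\ne\emptyset$. Each job, block or member of $A$ lies in the footprint of at most $K+1$ members of $O$. By the bounds on the in-degrees and the path lengths, each member of $O$ lies in $T(o)$ for at most $(K+2)^{q-1}$ placements $o$. With (2) it follows that each edge interferes with at most $\lambda(K+2)^q=\Gamma$ edges.

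Suppose that (6) fails. Apply Lemma 3.6, and put $X_t=T(Y_t)$. The union of these sets is contained in $O$, so it is a schedule. Property 1 and (2) give $|F(X_t)|\le\theta\lambda=w$. Property 2 shows that the sets form a chain, and its length is at most $L$. By property 3 and (3), the chain is improving. This contradiction proves (6).

*Step 3: Counting.* Members of $D_i$ have one neighbor in $A_i$, edges of $H$ have two, and all other members of $O_i$ have at least three. Lemma 3.5 therefore gives
$$3|O_i|-2|D_i|-|E(H)|\ \le\ |O_i|+2|A_i|.\tag{7}$$
With (4) and (6) we get $2|O_i|\le3|A_i|+3|A|/q$. By (5),
$$|O_0|=|O_i|+|A|-|A_i|\le|A|+\frac12|A_i|+\frac3{2q}|A|\le\Bigl(\frac32+\frac3{2q}\Bigr)|A|.$$
Adding (1) proves the lemma. ∎

*Proof of Theorem 1.2.* By Lemmas 3.1 and 3.7,
$$|A|\ge\frac{(1-1/q)(1-2/q)}{3/2+7/(2q)}\,\mathrm{OPT}.$$
The fraction tends to $2/3$ as $q$ grows. ∎

**Remark 3.8.** Suppose that no interval of the instance is a proper subset of another. Then each $a\in A$ intersects at most two intervals of $O$, so the right side of (7) can be replaced by $3|A_i|$. The same calculation then gives the guarantee $3/4-\varepsilon$.

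## 4 Result Type B: Many Identical Machines

If $n\le m$, all jobs can be scheduled. We therefore assume $m<n$, which implies $\mathrm{OPT}\ge m$.

A *fractional schedule* $x$ gives non-negative weights to finitely many placements, with total weight at most one for each job. Its *mass* $|x|$ is the sum of all weights. Its load at time $t$ is the total weight of the placements that contain $t$.

For JISP, the following lemma amounts to solving a linear program. Windows can contain exponentially many placements, so in general we use projected gradient descent as in [28].

**Lemma 4.1.** *A fractional schedule with load at most $m$ and mass at least $\mathrm{OPT}-1$ can be computed in polynomial time.*

*Proof.* A *run* is a set $S$ of at most $n$ disjoint placements, in which jobs may repeat. Let $a_j(S)$ be the number of placements of job $j$ in $S$. Put $\eta=n^{-5}$ and $R=n^6$.

Given profits $y_j\in[0,1]$ that are multiples of $\eta$, we can find a run maximizing $\sum_ja_j(S)y_j$ in polynomial time. For each number of placements and each total profit, store the earliest time at which such a run can end. Extend runs by appending one job as early as possible.

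Start with $y^1_j=1$ for all $j$. For $t=1,\dots,R$, compute a best run $S_t$ for the profits $y^t$, and set
$$g^t_j=m\,a_j(S_t)-1,\qquad y_j^{t+1}=\min\{1,\max\{0,\ y_j^t-\eta g_j^t\}\}.$$
An optimal $m$-schedule, with job set $J^*$, splits into $m$ runs. Hence $m\sum_ja_j(S_t)y^t_j\ge\sum_{j\in J^*}y_j^t$, and so
$$\sum_j(1+g_j^ty_j^t)=\sum_j\bigl(m\,a_j(S_t)y_j^t+1-y_j^t\bigr)\ge\mathrm{OPT}.\tag{8}$$

Since $|g_j^t|\le n^2$, for $u\in\{0,1\}$ we have
$$(y_j^{t+1}-u)^2\le(y_j^t-u)^2-2\eta g_j^t(y_j^t-u)+\eta^2n^4.$$
Let $\bar g_j$ be the average of $g_j^t$ over $t$. Summing over $t$ and choosing the better $u$ gives
$$\frac1R\sum_tg_j^ty_j^t\le\min\{0,\bar g_j\}+\frac1{2\eta R}+\frac{\eta n^4}2=\min\{0,\bar g_j\}+\frac1n.$$
Together with (8), this yields $\sum_j\min\{1,\,1+\bar g_j\}\ge\mathrm{OPT}-1$.

Give weight $m/R$ to each occurrence of a placement in $S_1,\dots,S_R$. The load is at most $m$, and job $j$ has total weight $1+\bar g_j$. Finally, scale down the weights of each job whose total exceeds one, so that its total becomes one. ∎

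Call a job *settled* if one of its placements has weight one. The next lemma is one stage of the rounding.

**Lemma 4.2.** *Given a fractional schedule $x$, one can compute in polynomial time a fractional schedule $x'$ with support contained in that of $x$, such that*

1. *$|x'|=|x|$;*
2. *at every time, the load of $x'$ exceeds that of $x$ by at most 10;*
3. *the jobs that are not settled in $x'$ have total weight at most $|x|/2+2$.*

*Proof.* Sort the support of $x$ by start time and cut it into consecutive groups, closing a group as soon as its weight reaches 4. Every group has weight less than 5, and there are at most $|x|/4+1$ groups. Form a second family of groups in the same way, sorting by end time. In total there are $g\le|x|/2+2$ groups.

Consider the polytope of fractional schedules on the support of $x$ that give every group the same weight as $x$ does. It contains $x$. Let $x'$ be a vertex of it. Property 1 is immediate.

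The load at time $t$ is the weight of the placements with start at most $t$, minus the weight of those with end at most $t$. Each of these two sets consists of whole groups and part of one further group. Each of the two weights therefore changes by less than 5, which proves property 2.

Call a job *tight* if its total weight in $x'$ is one. Since $x'$ is a vertex, its support has size at most $g$ plus the number of tight jobs. Let $\sigma_j$ be the number of placements of job $j$ in this support, reduced by one if $j$ is tight. Then $\sigma_j\ge0$ and $\sum_j\sigma_j\le g$. A job of positive weight that is not settled has $\sigma_j\ge1$. So there are at most $g$ such jobs, which proves property 3. ∎

*Proof of Theorem 1.3.* Start with the fractional schedule of Lemma 4.1, and let $V$ be its mass. Repeat the following $r=\lceil\log_2m\rceil$ times: apply Lemma 4.2, move the placements of weight one to a set $Z$, and continue with the remaining jobs.

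Each stage turns a remaining mass $\mu$ into at most $\mu/2+2$. After $r$ stages the remaining mass is at most $V/2^r+4$. The total mass is preserved and $\mathrm{OPT}\ge m$, so
$$|Z|\ge(1-2^{-r})V-4\ge\Bigl(1-\frac1m\Bigr)\mathrm{OPT}-5\ge\Bigl(1-\frac6m\Bigr)\mathrm{OPT}.$$

The set $Z$ is an $(m+10r)$-schedule. Distribute it over $m+10r$ machines and keep the $m$ machines with the most jobs. This retains at least $\frac m{m+10r}|Z|\ge(1-\frac{10r+6}m)\mathrm{OPT}$ jobs. ∎

## 5 Result Type C: A Lower Bound for Identical Machines

A Label Cover instance consists of a bipartite graph $(U,V,E)$, a label set for each vertex, and for each edge $uv$ a map $\pi_{uv}$ from the labels of $u\in U$ to the labels of $v\in V$. A labeling satisfies $uv$ if $\pi_{uv}$ maps the label of $u$ to the label of $v$. We use the standard consequence of the PCP theorem and parallel repetition.

**Theorem 5.1 ([3, 13, 24]).** *There is a constant $\kappa\ge1$ such that, for every fixed $\rho\in(0,1/2]$, a formula $\varphi$ can be transformed in polynomial time into a Label Cover instance with the following properties.*

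- *All vertices of $U$ have the same degree.*
- *All degrees and all sizes of label sets are at most $D=\lfloor\rho^{-\kappa}\rfloor$.*
- *If $\varphi$ is satisfiable, some labeling satisfies all edges. Otherwise, no labeling satisfies more than a fraction $\rho$ of them.*

We first build a single layer. It consists of *rows*, each divided into the same number of *cells*, and of jobs whose placements are sets of consecutive cells of one row. An *assignment* chooses one placement for every job, and it may contain overlaps.

**Lemma 5.2.** *For fixed $\rho\in(0,1/2]$, one can compute from $\varphi$ in polynomial time a layer with $c=D^4\le\rho^{-4\kappa}$ cells per row, and with no more jobs than cells, such that:*

1. *If $\varphi$ is satisfiable, some assignment covers every cell at most once.*
2. *Every assignment covers some cell of every row.*
3. *If $\varphi$ is unsatisfiable, then under every assignment at most a fraction $\rho$ of the rows have no cell that is covered at least twice.*

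*Proof.* Say that two vertex-label pairs $(u,a)$ and $(u',a')$ with $u\ne u'$ in $U$ *clash* if $\pi_{uv}(a)\ne\pi_{u'v}(a')$ for some common neighbor $v$. A pair clashes with at most $D^3$ other pairs.

Create a row for each $u\in U$. Divide it into $D$ segments of $D^3$ cells, and give each label of $u$ its own segment. There are two kinds of jobs.

- For each $u$ there is a *selector*. Its placements are the segments of the labels of $u$.
- For each clash between $(u,a)$ and $(u',a')$ there is a job with two placements: one cell in the segment of $(u,a)$ and one cell in the segment of $(u',a')$. Different clashes use different cells.

There are at most $|U|(1+D^4/2)\le|U|c$ jobs. The selectors ensure property 2.

If a labeling satisfies all edges, place the selectors according to it. No two selected pairs clash, so each clash job can be placed in a segment that is not selected. This proves property 1.

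For property 3, let $S$ be the set of rows in which no cell is covered twice. The pairs selected in the rows of $S$ do not clash, because a clash job would overlap one of the two selectors. Hence every neighbor of $S$ can be labeled so that all edges incident to $S$ are satisfied. These edges form a fraction $|S|/|U|$ of $E$, so $|S|\le\rho|U|$. ∎

Properties 1–3 are preserved when we take disjoint copies of a layer.

*Proof of Theorem 1.4.* Let $C_0=1$. For $\ell\ge1$, let $\rho_\ell=1/(2C_{\ell-1})$, let $c_\ell\ge2$ be the number of cells per row in Lemma 5.2 for $\rho_\ell$, and let $C_\ell=C_{\ell-1}c_\ell$. Then $2C_\ell\le(2C_{\ell-1})^{4\kappa+1}$. So the largest $d$ with $C_d\le m$ satisfies $d=\Omega(\log\log m)$ and $d\le m$.

Construct the layers for $\rho_1,\dots,\rho_d$, and let $M$ be the product of their numbers of rows. Since $m$ is fixed, $M$ is polynomial in the size of $\varphi$. By taking disjoint copies, we make layer $\ell$ have exactly $MC_{\ell-1}$ rows. We arrange the layers as follows.

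- The time axis consists of $M$ blocks of length $C_d$. These are the rows of layer 1.
- Every row of layer $\ell$ is cut into $c_\ell$ cells of equal length. For $\ell<d$, these cells serve as the rows of layer $\ell+1$.
- For every block we add $m-d$ jobs whose only placement is the whole block.

The number of jobs is at most $M(m+C_1+\dots+C_d)\le3Mm$.

If $\varphi$ is satisfiable, each layer can be assigned with load at most one. Then all jobs fit on $m$ machines.

Now let $\varphi$ be unsatisfiable, and consider an $m$-schedule that omits $z$ jobs. Complete it to an assignment by placing the omitted jobs arbitrarily. In every block we descend through the layers. In the current row of layer $\ell$, we choose a cell that is covered most often by the jobs of layer $\ell$, and we continue inside this cell.

In layer $\ell$ we visit $M$ distinct rows, and each chosen cell is covered at least once. At most $\rho_\ell MC_{\ell-1}=M/2$ of the chosen cells are covered only once. The descent thus ends in $M$ time points, one per block, whose loads sum to at least
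$$M(m-d)+\tfrac32dM=Mm+\tfrac12dM.$$

The original $m$-schedule contributes at most $Mm$ to this sum. Every placement lies within one block, so each omitted job contributes at most one. Hence $z\ge dM/2$. This is at least a fraction $d/(6m)=\Omega(\log\log m/m)$ of all jobs. ∎

## 6 Concluding Remarks

We raised the guarantee for Job Interval Selection and for partial scheduling on unrelated machines from $1-1/e-\varepsilon$ to $2/3-\varepsilon$. For Job Interval Selection on $m$ identical machines, the best loss achievable in polynomial time lies between $\Omega(\log\log m/m)$ and $\mathcal O(\log m/m)$, unless $\mathsf P=\mathsf{NP}$.

We do not know whether $2/3$ is optimal. Remark 3.8 suggests $3/4$ as the next target, with nested intervals as the obstacle. It also remains to close the gap between $\log\log m$ and $\log m$. Theorem 1.4 needs several intervals per job, so it does not exclude a loss of $\mathcal O(1/m)$ for $P\mid r_j,d_j\mid\max k$. Finally, both algorithms rely on counting jobs, and we make no claims about weighted instances.

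## A Omitted Proofs from Section 3

### A.1 Construction of the blocks: Proof of Lemma 3.1

**The sweep.** Start a block at the earliest release date, and let $t$ be this time. A job is *eligible* if it has been picked fewer than $q^2$ times in total and has not been picked in the current block. Repeat the following.

- Among the placements of eligible jobs that start at or after $t$, pick one that ends first, and move $t$ to its end.
- If the current block now has $q^3$ picks, close it at $t$ and start a new block.

When no placement can be picked, stop and extend the current block to infinity. There are at most $q^2n$ picks, and each is found by inspecting every window once.

The picks are pairwise disjoint, so at most $\mathrm{OPT}$ distinct jobs are picked. Hence there are at most $q^2\,\mathrm{OPT}$ picks and at most $\mathrm{OPT}/q$ closed blocks. Call a job *frequent* if it was picked $q^2$ times. These picks lie in $q^2$ different blocks.

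**Jobs that are not frequent.** Take an optimal schedule and delete the placements that do not lie inside one block. Each boundary between blocks causes at most one deletion. The remaining schedule $O^-$ therefore has at least $(1-1/q)\mathrm{OPT}$ placements.

For a block $B$, let $O_B$ be the set of placements of $O^-$ in $B$ whose job is not frequent. We claim that $|O_B|\le2q^3=K$.

At most $q^3$ members of $O_B$ belong to a job picked in $B$. Let $[s,e)$ be any other member. Its job was eligible during the entire processing of $B$. Let $t_0$ be the start of $B$, and let $t_1<\dots<t_h$ be the ends of the picks in $B$, so $h\le q^3$. Take the largest $i$ with $t_i\le s$.

We have $i<h$. For a closed block this holds because $t_h$ is the end of $B$. For the last block it holds because otherwise the sweep would not have stopped. The greedy rule now gives $s<t_{i+1}\le e$. Disjoint placements have disjoint sets $(s,e]$, so there are at most $h$ such members. The claim follows.

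**Frequent jobs.** Mark each block independently with probability $1/q$. In an unmarked block $B$, use $O_B$. In a marked block, use the picks of frequent jobs. If a job now occurs several times, keep one occurrence. The result is a schedule with at most $K$ placements per block.

A job of $O^-$ that is not frequent is present with probability $1-1/q$. A frequent job is absent with probability $(1-1/q)^{q^2}\le1/q$. So some outcome has at least $(1-1/q)^2\,\mathrm{OPT}\ge(1-2/q)\mathrm{OPT}$ placements.

**Discretization.** In this outcome, shift the placements of each block as far left as possible, keeping their order, their windows and their block. Call the result $O$. Every start time in $O$ is the start of a block or a release date, plus a sum of fewer than $K$ processing times from the input. Let $\mathcal P$ be the set of all placements that lie inside one block and have a start time of this form. Since $K$ is a constant, $\mathcal P$ can be listed in polynomial time, and it contains $O$. ∎

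### A.2 Finding a dense subgraph: Proof of Lemma 3.6

**Reduction to minimum degree three.** Let $H_1$ be a subgraph of $H$ with $|E(H_1)|>(1+1/q)|V(H_1)|$ and with as few vertices as possible. This inequality would survive the deletion of any of the following:

- a vertex of degree at most one;
- a component that is a cycle;
- $q$ consecutive vertices of degree two on a path, with their $q+1$ incident edges.

So $H_1$ contains none of these. Suppress all its vertices of degree two. This gives a non-empty multigraph $H_2$ of minimum degree at least three, where a loop counts twice. Each edge of $H_2$ represents a path of at most $q$ edges of $H$.

Say that two edges of $H_2$ interfere if their paths contain interfering edges. Each edge then interferes with at most $\Gamma'=q\Gamma$ edges. Let $b$ be the smallest integer with $(3/2)^b\ge62\Gamma'$, and put $\theta=6bq$. Note that $b\ge3$.

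**Growing a tree.** Choose a root in $H_2$, and let $V_0$ contain only the root. In step $t=0,1,\dots$ we construct $V_{t+1}$.

At each vertex of $V_t$, choose two half-edges other than that of its parent edge. At the root, choose three. Process these half-edges one at a time. We skip a half-edge if its edge has already been accepted. Otherwise, its edge is *blocked* if it interferes with an edge accepted in a step numbered at most $t-b$, and it is *accepted* if not. There are two kinds of accepted edges.

- If the other endpoint has not been reached before, it joins $V_{t+1}$, and the edge becomes its parent edge.
- Otherwise the edge is *extra*.

We stop as soon as two extra edges have been accepted.

Let $n_t=|V_t|$, and consider the steps that finish before we stop. Each chosen half-edge produces a new vertex, or is blocked, or belongs to the single extra edge. The last case occurs at most twice in total. Nothing is blocked before step $b$. Hence
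$$1\le n_1\le3,\qquad 2\le n_2\le6,\qquad n_3\ge12-2\cdot4=4.$$

We show by induction that $n_{t+1}\ge\frac32n_t$ for $t\ge3$. This also gives $n_t\ge(3/2)^t$ for $t\ge3$. For $t<b$ we have $n_{t+1}\ge2n_t-2\ge\frac32n_t$.

For $t\ge b$, put $\zeta=(2/3)^bn_t$, so $\zeta\ge1$. The number of edges accepted in steps at most $t-b$ is at most
$$1+n_1+\dots+n_{t-b+1}\ \le\ 10+n_t\sum_{u\ge b-1}(2/3)^u\ =\ 10+4.5\zeta\ \le\ 14.5\zeta.$$
Each of these edges blocks at most $2\Gamma'$ half-edges. Therefore
$$n_{t+1}\ge2n_t-2-29\Gamma'\zeta\ge2n_t-31\Gamma'\zeta\ge\tfrac32n_t,$$
which completes the induction.

Since $n_t\le\nu$, the process stops in a step numbered at most $\max\{3,\log_{3/2}\nu\}$. As $\nu\ge2$, it takes at most $4\log_2\nu$ steps.

**Extracting the subgraph.** Take the two extra edges and the tree paths from their endpoints to the root. These form a tree with two additional edges, so there are more edges than vertices. At most six of these edges were accepted in any one step.

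Divide the steps into consecutive groups of $b$ steps. Let $Y_t$ consist of the edges of $H$ on the paths represented by the selected edges that were accepted in the $t$-th group. There are at most $4\log_2\nu\le\theta\log_2\nu$ groups, and $|Y_t|\le6bq=\theta$. This is property 1.

Two accepted edges that interfere were accepted fewer than $b$ steps apart, which gives property 2. Replacing an edge by a path adds equally many edges and vertices, which gives property 3. ∎
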